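# The critical Orlicz exponent for Monge–Ampère equations of big forms on compact Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dang, Zhang and Zhou solved the complex Monge–Ampère equation of a big form on a compact Hermitian n-fold, with minimal singularities, for densities in $L\log^pL$ with $p>2n$. We determine the critical exponent: it is $n$ for $n=2,3$ and $2n-2$ for $n\ge4$. In particular, Kołodziej's condition is not sufficient in general. The proof rests on a lower bound for the total Monge–Ampère mass that is sharp up to logarithms. We also show that the infimum of this mass can be zero.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$, with a Hermitian form $\omega$ and a smooth probability volume form $dV$. Write $|E|=\int_EdV$ and $\theta_u=\theta+dd^cu$.

A smooth real $(1,1)$-form $\theta$, not necessarily closed, is *big* if $\theta_\rho$ dominates a Hermitian form for some $\rho\le0$ with analytic singularities. Rescaling $\omega$, we assume $\theta_\rho\ge\omega$. Put
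$$\Omega=\{\rho>-\infty\},\qquad V_\theta=\sup\{u\in \mathrm{PSH}(\theta):u\le0\},\qquad v_-(\omega)=\inf_{u\in\mathrm{PSH}(\omega)\cap L^\infty}\int_X\omega_u^n .$$
Given $\lambda\ge0$ and a probability density $f$, we seek $c>0$ and a $\theta$-psh function $\varphi$ with *minimal singularities*, that is, $\varphi=V_\theta+O(1)$, such that
$$\theta_\varphi^n=ce^{\lambda\varphi}f\,dV\ \text{ on }\Omega,\qquad \sup_X\varphi=0. \tag{1}$$

### Previous results

Suppose $\int f\,h(\log^+f)\,dV<\infty$ with $h$ nondecreasing. Kołodziej's condition [Ko] is
$$\int^\infty h^{-1/n}\,dt<\infty. \tag{K}$$
For $L\log^pL$ it means $p>n$. Up to a doubling assumption, (K) suffices when $\theta$ is Hermitian, or semipositive with $v_-(\theta)>0$. See [KN], [GL3] and [DZZ, Theorems A and B].

For big forms, Boucksom–Guedj–Lu [BGL] solved (1) for $f\in L^{1+\varepsilon}$, extending the Kähler case [BEGZ]. The best previous result is due to Dang–Zhang–Zhou [DZZ, Theorem C]. It requires (K) and a further Condition (I). The latter bounds $h$ below by a product of two increasing functions that both satisfy (K), so it forces $h(t)\gtrsim t^{2n}$.

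### New results

**Theorem 1.** *Let $\theta$ be big, and let $q$ be one of the following functions:*

- *(a) $q(t)=t^{n-2}\log^2t$, with $X$ arbitrary;*
- *(b) $q(t)=\log^3t$, if $n=3$;*
- *(c) $q(t)=1$, if $v_-(\omega)>0$.*

*Let $h:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_2^\infty(q/h)^{1/n}dt<\infty$. Let $f$ be a probability density with $\int f\,h(\log^+f)\,dV\le H$. Then for every $\lambda\ge0$, equation (1) has a solution that is continuous on $\Omega$ and satisfies*
$$V_\theta-C\le\varphi\le V_\theta .$$
*The constant $C$ depends only on $X,\omega,dV,\theta,h,H$.*

Case (a) covers $L\log^pL$ for all $p>2n-2$, so it strictly contains [DZZ, Theorem C]. The constant is moreover independent of $\lambda$. Case (c) requires only (K), and it applies to all surfaces and all manifolds in the Fujiki class [GL2].

**Theorem 2.** *For each $n\ge4$ there are a compact $n$-fold $X$, a semipositive big form $\theta$, and a probability density $f$ lying in $L\log^pL$ for every $p<2n-2$, such that no bounded $\theta$-psh function satisfies $\theta_\varphi^n\ge cf\,dV$ with $c>0$. Since $V_\theta=0$, equation (1) has no solution with minimal singularities for any $\lambda\geq 0$.*

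Let $p_n$ be the infimum of all $p$ such that (1) has a solution with minimal singularities for every big form on every compact $n$-fold and every probability density in $L\log^pL$.

**Corollary.** *We have $p_2=2$, $p_3=3$, and $p_n=2n-2$ for $n\ge4$.*

Besides Theorems 1 and 2, this uses only the classical bound $p_n\ge n$. To recall it, take $\theta=\omega$ and $f\asymp|z|^{-2n}(-\log|z|)^{-n-1}\log(-\log|z|)$ near a point. This density lies in $L\log^pL$ for $p<n$. Its mass on a ball of radius $r$ is not $O(|\log r|^{-n})$, as the mass of a bounded potential must be.

The exponent $2n-2$ comes from the following estimate.

**Theorem 3.** *(a) If $u$ is continuous and $\omega$-psh, and $\omega_u^n\le e^tdV$ with $t\ge2$, then*
$$\int_X\omega_u^n\ge C^{-1}t^{2-n}(\log t)^{-2},\qquad C=C(X,\omega,dV).$$
*(b) For each $n\ge3$ there is a compact Hermitian $n$-fold on which, for all large $t$, some such $u$ has $\int_X\omega_u^n\le Ct^{2-n}(\log t)^{2n}$. In particular $v_-(\omega)=0$.*

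Whether $v_-(\omega)$ is always positive was left open in [BGL]. Part (b) also disproves the expectation in [GL3, §1.1.2] that big semipositive forms have $v_->0$. Xia–Zhang [XZ] recently showed that the *supremum* of the masses can be infinite. In their example the infimum is positive.

Section 7 shows that uniqueness cannot be added to Theorem 1 when $\lambda=0$. We do not decide the endpoint $p=2n-2$ for $n\ge4$, or the optimal logarithmic factors in $q$.

## 2. Tools

We use Bedford–Taylor theory freely, together with the following results.

**(F1) Domination** [BGL, Lemma 4.2]. Let $u,v$ be $\theta$-psh, where $u$ has minimal singularities and $v\ge\rho-O(1)$. If $\theta_u^n\le\kappa\,\theta_v^n$ on $\{u<v\}\cap\Omega$ for some $\kappa<1$, then $u\ge v$. This includes the case $\theta=\omega$, $\rho=0$.

**(F2) Subsolutions** [GL3, §2.1]. There is $c_1>0$ such that for every $g\ge0$ with $\|g\|_2\le1$, some $\omega$-psh $\phi$ satisfies $-1\le\phi\le0$ and $\omega_\phi^n\ge c_1g\,dV$.

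**(F3) Bounded densities.** For bounded nonzero $f\ge0$, equation (1) has a solution with minimal singularities [BGL, Theorems D and 4.6]. If $\theta=\omega$, it has a continuous solution [KN], [Ng].

**(F4) Capacity near the minimum** [KN, Lemma 5.4]. Let $\mathrm{cap}(E)=\sup\{\int_E\omega_\phi^n:\phi\in\mathrm{PSH}(\omega),\,-1\le\phi\le0\}$. There are $\tau\in(0,1)$ and $C$ such that every bounded $\omega$-psh $v$ satisfies
$$\mathrm{cap}\{v<\inf v+3\tau\}\le C\int_X\omega_v^n.$$

**(F5)** If $\varphi$ has minimal singularities and $\theta_\varphi^n\ge g\,dV$, then $\int g^{1/n}dV\le C$. This is the mixed Monge–Ampère inequality [Ng, Lemma 1.9], integrated against a Gauduchon metric.

**(F6) Skoda's estimate.** There are $\gamma,C>0$ with $\int e^{-\gamma u}dV\le C$ for all $\theta$-psh $u$ with $\sup u=0$.

The method of combining subsolutions with (F1) is taken from [GL3], [BGL], [Fa] and [DZZ].

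Fix finitely many charts, each containing a closed ball $\overline{B_3^\alpha}$, such that the unit balls $B_1^\alpha$ cover $X$. Let $\phi$ be psh on $B_3^\alpha$ with $-1\le\phi\le0$. Extend $\max(\phi,|z|^2-6)$ to $X$ by a fixed smooth function, then rescale and subtract a constant. This gives
$$\tilde\phi\in\mathrm{PSH}(\omega),\qquad -1\le\tilde\phi\le0,\qquad\omega_{\tilde\phi}\ge C^{-1}dd^c\phi\ \text{ on }B_2^\alpha. \tag{2}$$
In particular the Bedford–Taylor capacity satisfies $\mathrm{Cap}(K,B_3)\le C\,\mathrm{cap}(K)$ for $K\subset B_2^\alpha$.

For continuous $\omega$-psh $u,u'$, Stokes' theorem and uniform smooth approximation give
$$\int_X\omega_{u'}^n-\int_X\omega_u^n=\int_X(u'-u)\,dd^c\sum_{j=0}^{n-1}\omega_{u'}^j\wedge\omega_u^{n-1-j}. \tag{3}$$
The last $dd^c$ is a linear combination of terms $dd^c\omega\wedge S_{n-2}$ and $d\omega\wedge d^c\omega\wedge S_{n-3}$, where $S_k$ is a product of $k$ factors $\omega_u$ or $\omega_{u'}$.

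In coordinates we write $u^\delta(z)=\sup_{|\xi|\le\delta}u(z+\xi)$.

**Lemma 2.1.** *If $|u|\le M$ and $u+M|z|^2$ is psh on $B_3$, then $\int_{B_2}(u^\delta-u)\le CM\sqrt\delta$ for $0<\delta\le1/16$.*

*Proof.* Adding $M|z|^2$ changes $u^\delta-u$ by $O(M\delta)$, so assume $u$ is psh. Its mollification $\tilde u\ge u$ at scale $\sqrt\delta$ has gradient at most $CM/\sqrt\delta$. Hence $u^\delta\le\tilde u+CM\sqrt\delta$. By Fubini, $\int_{B_2}(\tilde u-u)\le CM\sqrt\delta$. ∎

## 3. The lower bound for the mass

The idea is that a sublevel set of small capacity has exponentially small projections to $\mathbb C^2$. On such a set the torsion terms in (3) are negligible.

We first show that sublevel sets are thick. The proof uses Kiselman's transform [Ki] as in [D+], with a gluing as in [BK].

**Lemma 3.1.** *Let $u$ be as in Theorem 3(a). Then $\operatorname{osc}u\le Ct$. For each $\tau\in(0,1]$ there is $C_\tau$ such that $|u(x)-u(y)|\le\tau$ whenever $\operatorname{dist}(x,y)\le e^{-C_\tau t}$.*

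*Proof.* Normalize $\sup u=0$. If $0<b\le1$ and $\psi$ is bounded and $(1-b)\omega$-psh, then
$$|\{u<\psi\}|\le(c_1b^ne^{-t}/2)^2\quad\Longrightarrow\quad u\ge\psi-b. \tag{4}$$
Indeed, take $\phi$ from (F2) for $g=2e^tc_1^{-1}b^{-n}\mathbf 1_{\{u<\psi\}}$, and apply (F1) to $u$ and $\psi+b\phi$. Taking $b=1$ and $\psi=-Ct$ and using (F6) proves the first claim.

For small $0<\delta\le b$, define near $\overline{B_2^\alpha}$
$$\Phi_\alpha(z)=\inf_{0<r<\delta}\Big(u^r(z)+b\log\frac\delta r+\frac{K_1r^2}b\Big).$$
For $|\xi|\le1$ and $|\zeta|<\delta$, the pullback of $\omega$ under $(z,\zeta)\mapsto z+\zeta\xi$ is at most
$$(1+K_1b)\,\omega(z)+K_1b^{-1}dd^c|\zeta|^2,$$
for a suitable fixed $K_1$. So the expression under the infimum, with $r=|\zeta|$, is $(1+K_1b)\omega(z)$-psh in $(z,\zeta)$. Locally $\omega$ can be approximated from above by constant forms. Kiselman's minimum principle therefore shows that $\Phi_\alpha$ is $(1+K_1b)\omega$-psh. Also $u\le\Phi_\alpha\le u^\delta+K_1b$.

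Coordinate changes are bi-Lipschitz, so $|\Phi_\alpha-\Phi_\beta|\le K_2b$ on overlaps. Choose a smooth $-1\le\chi\le0$, equal to $0$ on $B_1$ and to $-1$ near $\partial B_2$. Then
$$\Phi(x)=\max_{\alpha:\,x\in B_2^\alpha}\big(\Phi_\alpha+2K_2b\chi\big)(x)$$
is $(1+Kb)\omega$-psh on $X$, for a fixed $K\ge\max(1,K_1)$. It satisfies $u\le\Phi\le Kb$, and $\Phi\ge\Phi_\alpha$ on $B_1^\alpha$. Lemma 2.1 gives $\int(\Phi-u-Kb)_+dV\le Ct\sqrt\delta$.

Take $b=\varepsilon\tau/t$, with $\varepsilon$ so small that $Kb\le\tau/8$ and $2Kb\|\Phi\|_\infty\le\tau/8$. The function $\psi=(1-2Kb)\Phi-\tau/2$ is $(1-b)\omega$-psh, and
$$|\{u<\psi\}|\le|\{\Phi-u-Kb>\tau/4\}|\le Ct\sqrt\delta/\tau .$$
For $\delta=e^{-C'_\tau t}$ with $C'_\tau$ large, (4) gives $u\ge\psi-b>\Phi-\tau$.

Thus for each $z\in B_1^\alpha$ there is $r<\delta$ with $u^r(z)+b\log(\delta/r)<u(z)+\tau$. This forces both $u^r(z)<u(z)+\tau$ and $r>\delta e^{-t/\varepsilon}$. ∎

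The next lemma is a slicing estimate in the spirit of [ACKPZ].

**Lemma 3.2.** *Let $n\ge3$, let $K\subset\overline{B_1}\subset\mathbb C^n$ be compact and nonempty, and let $K_r$ be its closed $r$-neighbourhood, where $0<r\le1/2$. For every coordinate projection $\pi:\mathbb C^n\to\mathbb C^2$,*
$$\operatorname{vol}\pi(K)\le C\exp\Big(-C^{-1}\big[\,|\log r|^{n-2}\,\mathrm{Cap}(K_r,B_3)\big]^{-1/2}\Big).$$

*Proof.* Let $U$ be the relative extremal function of $K_r$ in $B_3$. Since $K_r$ is a union of closed balls, $U$ is continuous, equals $-1$ on $K_r$, and vanishes on $\partial B_3$. Its total mass is $\mathrm{Cap}(K_r,B_3)$.

Let $O$ be the open $r/2$-neighbourhood of $\pi(K)$. For $y\in O$, the slice $D_y=B_3\cap\pi^{-1}(y)$ contains a closed ball $\overline B(p,r/2)$ on which $U=-1$. On $D_y$, compare $U$ with
$$-\frac12+\frac{\max\{\log(|z-p|/6),\,\log(r/12)\}}{4\log(12/r)}\in\Big[-\frac34,-\frac12\Big].$$
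The comparison principle gives
$$\int_{D_y}U^2(dd^cU)^{n-2}\ge C^{-1}|\log r|^{2-n}.$$

Let $g$ be smooth and psh on the ball $B_3'\subset\mathbb C^2$, with $-1\le g\le0$. For closed positive $S$ and $j\ge1$, integration by parts gives Błocki's inequality [Bł]
$$\int(-U)^j\,dd^c(g\circ\pi)\wedge S\le j\int(-U)^{j-1}dd^cU\wedge S.$$
Fubini's theorem on slices extends to continuous psh functions by uniform approximation. Using it, and then Błocki's inequality twice, we get
$$C^{-1}|\log r|^{2-n}\int_O(dd^cg)^2\le\int_{B_3}U^2(dd^cU)^{n-2}\wedge\pi^*(dd^cg)^2\le2\,\mathrm{Cap}(K_r,B_3).$$
Since $O$ is open, regularization gives $\mathrm{Cap}(O,B_4')\le C|\log r|^{n-2}\mathrm{Cap}(K_r,B_3)$. We conclude by the volume–capacity inequality in $\mathbb C^2$ [ACKPZ], namely $\operatorname{vol}O\le C\exp(-C^{-1}\mathrm{Cap}(O,B_4')^{-1/2})$. ∎

**Proof of Theorem 3(a).** On surfaces $v_-(\omega)>0$, so let $n\ge3$. Normalize $\sup u=0$, and take $\tau$ from (F4). For $s\ge\min u$ put
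$$u_s=\max(u,s),\qquad A(s)=\int_X\omega_{u_s}^n,\qquad\eta(s)=\max_{\alpha,\pi}\operatorname{vol}\pi\big(\{u\le s\}\cap\overline{B_1^\alpha}\big).$$

By Lemma 3.1, the closed $e^{-Ct}$-neighbourhood of $\{u\le s+\tau\}$ lies in $\{u_s<s+3\tau\}$. By (F4) this set has capacity at most $CA(s)$. Lemma 3.2 gives
$$\eta(s+\tau)\le C\exp\big(-C^{-1}(t^{n-2}A(s))^{-1/2}\big). \tag{5}$$

Next apply (3) with $u'=u_s$, where $s\le1$. We have $0\le u_s-u\le Ct\,\mathbf 1_{\{u\le s\}}$. In a chart, the torsion terms are dominated by
$$C(dd^c|z|^2)^2\wedge(dd^cw)^{n-2},\qquad w=u+u_s+C|z|^2.$$
The form $(dd^c|z|^2)^2$ is a constant times the sum, over all $\pi$, of the pullbacks of the volume form of $\mathbb C^2$. By the Chern–Levine–Nirenberg inequality, $(dd^cw)^{n-2}$ has mass at most $Ct^{n-2}$ on each slice of $\overline{B_1}$. Hence
$$A(s)\le\int_X\omega_u^n+Ct^{n-1}\eta(s). \tag{6}$$

Let $a=\varepsilon t^{2-n}(\log t)^{-2}$ and suppose $\int\omega_u^n\le a$. If $s\le0$ and $A(s)\le2a$, then (5) and (6) give
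$$A(s+\tau)\le a+C\,t^{\,n-1-1/(C\sqrt{2\varepsilon})}\le2a,$$
provided $\varepsilon$ is small, independently of $t\ge2$. Starting from $s=\min u$, we reach some $s\ge0$ with $A(s)\le2a$. But then $A(s)=\int\omega^n$, which is a contradiction for small $\varepsilon$. ∎

Let $g\le e^t$ be a probability density, and solve $\omega_u^n=cg\,dV$ with $u$ continuous and $\sup u=0$. Since $\int g^{1/n}dV\ge e^{-t(1-1/n)}$, (F5) and Lemma 3.1 give
$$\omega_u^n\le e^{Ct}dV,\qquad u\ge-Ct. \tag{7}$$
Here $c=\int\omega_u^n$, which is bounded below by Theorem 3(a), or by $v_-(\omega)$. If only $\int g\,dV\le1$, we apply this to $g+1-\int g\,dV$. This proves:

**Corollary 3.3.** *In cases (a) and (c) of Theorem 1, let $t\ge2$, $0\le g\le e^t$ and $\int g\,dV\le1$. Then some $\omega$-psh $u$ satisfies $-Ct\le u\le0$ and $\omega_u^n\ge g\,dV/(Cq(t))$.*

## 4. A refinement on threefolds

No mass is lost near a smooth divisor in a threefold, because a surface carries a $dd^c$-closed metric.

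**Lemma 4.1.** *Let $n=3$, and let $Z$ be a smooth divisor with canonical section $s$, where $|s|\le1$. There is $C_0$ with the following property. Suppose $t\ge2$, $C_0\log t\le L\le t$, $0\le g\le e^t$, $\int g\,dV\le1$, and $g=0$ on $\{|s|>e^{-L}\}$. Then some $\omega$-psh $u$ satisfies*
$$-C_0L\le u\le0,\qquad\omega_u^3\ge C_0^{-1}(L/t)^3g\,dV.$$

*Proof.* The statement does not depend on the choice of $\omega$. After multiplying $\omega$ by a positive function, Gauduchon's theorem lets us assume $dd^c(\omega|_Z)=0$. After scaling, $\log|s|$ is $\omega/2$-psh.

*Step 1: the torsion near $Z$.* If $\phi$ is $\omega$-psh with $\operatorname{osc}\phi\le Ct$, then for small $r$,
$$\int_{\{|s|<r\}}|dd^c\omega\wedge\omega_\phi|\le Ctr. \tag{8}$$
To see this, take coordinates with $Z=\{z_3=0\}$, and let $S_{j\bar k}$ be the coefficients of $\omega_\phi$. In $dd^c\omega\wedge\omega_\phi$, the measure $S_{3\bar3}$ is multiplied by a function that is $O(|z_3|)$. By Cauchy–Schwarz the integrand is therefore at most
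$$C\big(rS_{3\bar3}+r^{-1}(S_{1\bar1}+S_{2\bar2})\big).$$
The mass of $S_{3\bar3}$ is at most $Ct$. Testing against cutoffs $\chi_1(z_1,z_2)\chi_2(z_3/r)$ shows that $S_{1\bar1}+S_{2\bar2}$ has mass at most $Ctr^2$ on $\{|s|<r\}$. This proves (8).

*Step 2: an auxiliary equation.* Put $a=(L/t)^3$. By (F3) there is a continuous solution of
$$\omega_u^3=e^{u/L}(ag\,dV+\omega^3).$$
Comparing $u$ with positive constants in (F1) gives $u\le0$. It suffices to prove $m:=\min u\ge-CL$, so assume $m\le-5L$.

Let $\phi=m+L+\max(\log|s|,-L)$. On $\{u<\phi\}$ we have $g=0$ and $u<-4L$. So $\omega_u^3\le8e^{-4}\omega_\phi^3$ there, and (F1) gives $u\ge\phi$. Consequently
$$\{u<m+L/2\}\subset\{|s|<e^{-L/2}\}. \tag{9}$$

*Step 3: comparison with a logarithmic pole.* Let $z_0\in B_1^\alpha$ be a minimum point of $u$. By Lemma 3.1, $\operatorname{osc}u\le Ct$, and $u\le m+1$ on $\overline B(z_0,e^{-R})$, where $R=C't$ with $C'$ large.

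Let $\ell\le0$ be $\log|z-z_0|$ multiplied by a fixed cutoff centred at $z_0$. For $C'$ large, the function
$$v=m+\frac L2+\frac L{4R}\max(\ell,-R)$$
is $\omega$-psh. Since $L>4$, the set $W=\{u<v\}$ contains $\overline B(z_0,e^{-R})$. Hence $\int_W\omega_v^3\ge C^{-1}a$. By (9), $W\subset\{|s|<e^{-L/2}\}$.

For $u'=\max(u,v)$ we have $\omega_{u'}^3\ge\mathbf 1_W\omega_v^3+\mathbf 1_{X\setminus W}\omega_u^3$. Using (3) and (8),
$$C^{-1}a\le\int_W\omega_u^3+\int_X(\omega_{u'}^3-\omega_u^3)\le e^{1+m/L}a+Ct^2e^{-L/2}.$$
Since $a\ge t^{-3}$ and $L\ge C_0\log t$, the last term can be absorbed on the left when $C_0$ is large. Thus $m\ge-CL$. ∎

## 5. Proof of Theorem 1

Put $Q(t)=t^nq(t)$.

**Proposition 5.1.** *Let $t\ge2$, $0\le g\le e^t$, $\int g\,dV\le1$, and $g=0$ on $\{\rho<-t\}$. For every $\theta$-psh $\psi$ with $\rho\le\psi\le0$ there is a $\theta$-psh $v$ with*
$$\psi-1\le v\le\psi,\qquad\theta_v^n\ge\frac{g\,dV}{CQ(t)}.$$
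*Here $C$ is independent of $t$, $g$ and $\psi$.*

*Proof.* If $u$ is $\omega$-psh and $-L\le u\le0$ with $L\ge1$, put
$$v=\Big(1-\frac1{3L}\Big)\psi+\frac1{3L}\max(\rho+u,\psi-3L).$$
This function is $\theta$-psh and satisfies $\psi-1\le v\le\psi$. On the open set $\{\rho>-2L\}$ the maximum equals $\rho+u$, so
$$\theta_v^n\ge(3L)^{-n}\omega_u^n\quad\text{on }\{\rho>-2L\}. \tag{10}$$
Together with Corollary 3.3, this proves cases (a) and (c).

In case (b), take a composition of blow-ups $\pi:Y\to X$, isomorphic over $\Omega$, such that $\rho\circ\pi=\sum a_i\log|s_i|+O(1)$. Here $a_i>0$, $|s_i|\le1$, and each divisor $\{s_i=0\}$ is smooth. For suitable metrics and $b_i\ge0$, the current $\pi^*\omega+dd^c\sum b_i\log|s_i|$ dominates a Hermitian form $\omega_Y$.

Replace $(X,\omega,\theta,\rho)$ by $(Y,\omega_Y,\pi^*\theta,\rho\circ\pi+\sum b_i\log|s_i|)$. The hypotheses persist with $Ct$ in place of $t$, and $\pi^*\theta$-psh functions descend to $X$. So we may assume that $\rho$ is bounded or that $\rho\ge C_1\min_i\log|s_i|-C_1$, with $C_1\ge1$.

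Let $L_0=C_2\log t$ with $C_2$ large. Then $\{\rho\ge-t\}$ is covered by $\{\rho\ge-L_0\}$ and the $O(\log t)$ sets
$$\{-2L\le\rho<-L\}\cap\{|s_i|\le e^{-L/(2C_1)}\},\qquad L=2^jL_0<t,\quad j\ge0 .$$
For each of the latter sets, Lemma 4.1 and (10) give a function $v$ with $\theta_v^3\ge g\,dV/(Ct^3)$ on that set.

For the first set, apply Corollary 3.3, case (c), on $\mathbb P^3$. For each chart it gives a psh function on $B_3^\alpha$, bounded by $Ct$, whose Monge–Ampère measure dominates $g\,dV$ on $B_1^\alpha$. By (2) and averaging, we get an $\omega$-psh $u$ with $-1\le u\le0$ and $\omega_u^3\ge g\,dV/(Ct^3)$. Then (10) with $L=L_0$ gives $\theta_v^3\ge g\,dV/(Ct^3\log^3t)$ on $\{\rho\ge-L_0\}$.

Finally take a convex combination, giving this last function weight at least $1/2$ and each of the others weight at least $1/(C\log t)$. ∎

**Lemma 5.2.** *Let $f$ be as in Theorem 1. Given $\Lambda,B>0$ and $\varepsilon\in(0,1]$, there is $\delta>0$, depending on $f$ only through $h$ and $H$, with the following property. Let $\varphi,\psi$ be $\theta$-psh, where $\varphi$ has minimal singularities and $\rho-B\le\psi\le0$. Put $E=\{\varphi<\psi\}\cap\Omega$. If $|E|\le\delta$ and $\theta_\varphi^n\le\Lambda f\,dV$ on $E$, then $\varphi\ge\psi-\varepsilon$.*

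*Proof.* Replace $\rho$ by $\rho-B$. Splitting $f$ at height $e^{t/2}$ shows that
$$|E'|\le e^{-t}\quad\Longrightarrow\quad\int_{E'}f\,dV\le m(t):=e^{-t/2}+\frac H{h(t/2)}.$$
Since $h$ is monotone and $q(2t)\asymp q(t)$, the integral hypothesis gives
$$\sum_k\big(Q(2^k)\,m(2^k)\big)^{1/n}<\infty. \tag{11}$$

Let $F$ be the probability density proportional to $f+e^{-\gamma\rho}$. Let $\delta=e^{-2^j}$, with $j$ to be chosen. Partition $E$ into
$$E_j=E\cap\{\log F<2^{j+1}\},\qquad E_k=E\cap\{2^k\le\log F<2^{k+1}\}\quad(k>j).$$
For all $k\ge j$ we have $|E_k|\le e^{-2^k}$. So $g_k=\mathbf 1_{E_k}f/m(2^k)$ satisfies the hypotheses of Proposition 5.1 with $t=C2^k$. We obtain $\theta$-psh functions $v_k$ with $\psi-1\le v_k\le\psi$ and
$$a_k^n\,\theta_{v_k}^n\ge2\Lambda\mathbf 1_{E_k}f\,dV,\qquad a_k:=\big(C\Lambda\,Q(2^k)\,m(2^k)\big)^{1/n}.$$

By (11), choose $j$ so that $a=\sum_{k\ge j}a_k\le\varepsilon$. Then $v=(1-a)\psi+\sum_{k\ge j}a_kv_k$ is $\theta$-psh and $\psi-\varepsilon\le v\le\psi$. Since $\theta_v^n\ge a_k^n\theta_{v_k}^n$ for each $k$, we have $\theta_v^n\ge2\theta_\varphi^n$ on $E$. The set $E$ contains $\{\varphi<v\}\cap\Omega$, so (F1) gives $\varphi\ge v$. ∎

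**Proof of Theorem 1.** Put $f_j=\min(f,j)$, and choose $J=J(h,H)$ with $\int f_J\,dV\ge1/2$. For $j\ge J$, let $(\varphi_j,c_j)$ solve (1) for $f_j$, as in (F3).

*The uniform estimate.* By (F6) there is a uniform $R$ with $|\{\varphi_j<-R\}|\le1/(4J)$. Hence
$$\int_{\{\varphi_j\ge-R\}}f_j^{1/n}dV\ge J^{1/n-1}/4.$$
Now (F5) gives $c_je^{-\lambda R}\le\Lambda$, with $\Lambda$ independent of $j$ and $\lambda$. Therefore $\theta_{\varphi_j}^n\le\Lambda f\,dV$ on $\{\varphi_j<-R\}$.

Apply Lemma 5.2 to $\varphi_j+R'$ and $\psi=V_\theta$, with $\varepsilon=1$. Here $R'\ge R$ is chosen by (F6) so that $|\{\varphi_j<-R'\}|\le\delta$. We get $\varphi_j\ge V_\theta-R'-1$.

*Existence.* Pass to a subsequence with $c_j\to c$ and $\varphi_j\to\varphi$ in $L^1$. Apply Lemma 5.2 to $\varphi_j+\varepsilon$ and $\varphi_k$, with constant $\Lambda e^{\lambda R}$. It gives $\varphi_j\ge\varphi_k-2\varepsilon$ for all large $j,k$. So the convergence is uniform on $\Omega$, and $\varphi$ satisfies (1) and the estimate. Moreover $c>0$, since otherwise (F1) would give $\varphi\ge\varphi+1$.

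*Continuity.* By [De] there are $(\theta+\varepsilon_j\omega)$-psh functions $\psi_j\searrow\varphi$ with analytic singularities, where $\varepsilon_j\to0$. They are continuous on $\Omega$. The functions
$$\psi_j'=(1-\varepsilon_j)(\psi_j-\sup\psi_j)+\varepsilon_j\rho$$
are $\theta$-psh, lie between $\rho-C$ and $0$, and tend to $\varphi$ in $L^1$. Lemma 5.2 gives $\psi_j'-o(1)\le\varphi\le\psi_j$. Hence $\psi_j\to\varphi$ locally uniformly on $\Omega$. ∎

## 6. The examples

We use torus bundles whose monodromy stretches a small disc until it is almost dense in the fibre. A potential that is low near the disc is then low on a whole fibre. So it cannot dip much near the disc, and this limits the mass it can spread there.

Fix $k\ge2$ and let $T=\mathbb C^k/\mathbb Z[i]^k$. Let $A\in GL_k(\mathbb Z)$ be the companion matrix of $\xi^k-3\xi^{k-1}+1$. By Rouché's theorem, $A$ has one eigenvalue $\mu>1$, and all the others have modulus less than some $\nu<1$. Let $\mathbf e$ be a unit eigenvector for $\mu$. For every $j\ge0$,
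$$\{\xi\mathbf e:|\xi|\le C\mu^j\}\ \text{ is } C\nu^j\text{-dense in }T. \tag{12}$$
Indeed, given $w\in T$, split a bounded representative of $A^{-j}w$ into its expanding and contracting parts, and apply $A^j$.

Let $\mathcal C=\mathbb C/2\pi i\mathbb Z$, with coordinate $z$ and $x=\operatorname{Re}z$. Choose a smooth $\chi\ge0$, supported in $(-1,1)$ and positive on $[-\frac12,\frac12]$. On $\mathcal C\times T$ put
$$\beta=\sum_{j\in\mathbb Z}\chi(x-j)\,dd^c|A^jw|^2 .$$
This form is semipositive, positive along $T$, and zero on each set $\{w=\text{const}\}$. It is invariant under $(z,w)\mapsto(z+1,A^{-1}w)$.

**Lemma 6.1.** *For every large $t$ there is an integer $3\le N\le C\log t$ with the following property. Let $U$ be $\beta$-psh near*
$$D=\{|x|\le3N,\ |\zeta|\le4\}\subset\mathcal C\times\mathbb C\times T,$$
*with $-M\le U\le0$ on $D$. Suppose $U(z_0,\zeta_0,w_0)\ge-\delta$ at a point with $N\le x_0\le N+1$ and $|\zeta_0|\le1/4$. Then for every $|x_1|\le1/2$,*
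$$\sup\{U:\ x=x_1,\ |\zeta|\le1,\ |w-\zeta\mathbf e/t|\le e^{-t}\}\ge-2\delta-C_M/t .$$

*Proof.* Put $\varepsilon=t^{-4k-8}$. With $C$ as in (12), choose $j=O(\log t)$ with $C\nu^j\le\varepsilon/2$. Then choose $N=O(\log t)$, $N\ge3$, so that $R=\mu^N/t$ satisfies $R\varepsilon/2\ge C\mu^j$.

Every point $(\zeta,w)$ with $|\zeta|\le1/2$ lies within $\varepsilon$ of
$$\Gamma=\{(\zeta',R\zeta'\mathbf e):|\zeta'|\le3/4\}\subset\mathbb C\times T.$$
Indeed, approximate $w-R\zeta\mathbf e$ by $\xi\mathbf e$ using (12), and take $\zeta'=\zeta+\xi/R$.

Let $-b$ be the supremum in the statement, and let $F=\{|\zeta|\le1,\ |w-\zeta\mathbf e/t|\le e^{-t}\}$. For fixed $(\zeta,w)$, the function $U$ is subharmonic in $z$. The three circles theorem gives
$$U(z_0,\cdot)\le-b\,\frac{3N-x_0}{3N-x_1}\le-\frac b2\quad\text{on }F.$$

Put $\phi(\zeta,w)=U(z_0,\zeta,A^{-N}w)$. By the definition of $\beta$, we have $dd^c\phi\ge-C\,dd^c|w|^2$, with $C$ independent of $t$. Since $\|A^{-N}\|\le t^C$, we have $\phi\le-b/2$ on every ball of radius $e^{-2t}$ centred on $\Gamma$.

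We now work on the universal cover. Let $y=(\zeta,w)$ with $|\zeta|\le1/2$, and take $p\in\Gamma$ within $\varepsilon$ of $y$. The function $\Psi(r)=\sup_{\overline B(p,r)}(\phi+C|\cdot-p|^2)$ is convex in $\log r$. Hence
$$\Psi(\varepsilon)\le\Psi(e^{-2t})+3t\big(\Psi(2\varepsilon)-\Psi(\varepsilon)\big).$$
Since $\Psi(\varepsilon)\ge\phi(y)$ and $\Psi(2\varepsilon)\le\phi^{3\varepsilon}(y)+C\varepsilon^2$, it follows that
$$\phi(y)\le-b/2+3t\big(\phi^{3\varepsilon}(y)-\phi(y)\big)+Ct\varepsilon^2 .$$

Average this over the ball of radius $1/t$ about $y_0=(\zeta_0,A^Nw_0)$. The submean inequality and Lemma 2.1 give
$$-\delta\le\phi(y_0)\le-b/2+Ct^{-2}+C_M\,t^{2k+3}\sqrt\varepsilon\le-b/2+C_M/t.\qquad∎$$

**Lemma 6.2.** *Let $R_j\ge4r_j>0$ for $1\le j\le n-1$. In $\mathcal C\times\mathbb C^{n-1}$ put*
$$P=\{|x|<1,\ |y_j|<R_j\},\qquad E=\{|x|<\tfrac12,\ r_j<|y_j|<2r_j\}.$$
*Let $\nu_E$ be normalized Lebesgue measure on $E$. Let $W\le0$ be bounded and psh on $P$, with $(dd^cW)^n\ge a\nu_E$. Suppose that $\sup\{W:x=x_1,\ |y_j|\le r_j\}\ge-\delta$ for every $|x_1|<1/2$. Then*
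$$a\le C_n\,\delta^n\prod_j\big(\log(R_j/r_j)\big)^{-1}.$$

*Proof.* Let $W^*$ be the supremum of the translates of $W$ under the compact torus that rotates $\mathcal C$ and the $y_j$. It is psh. The inequality $(dd^c\,\cdot\,)^n\ge a\nu_E$ is preserved by these translations, by finite maxima, and by regularized increasing limits. By Choquet's lemma it holds for $W^*$.

Write $W^*=\Psi(x,\log|y_1|,\dots,\log|y_{n-1}|)$. Then $\Psi\le0$ is convex and nondecreasing in each $\log|y_j|$. So $\Psi\ge-\delta$ on the box $E'$ corresponding to $E$. Every subgradient $p$ at a point of $E'$ therefore satisfies
$$|p_0|\le2\delta,\qquad0\le p_j\le\frac{\delta}{\log(R_j/2r_j)}\le\frac{2\delta}{\log(R_j/r_j)}.$$
The mass $(dd^cW^*)^n(E)$ is a dimensional constant times the volume of $\partial\Psi(E')$, and the lemma follows. ∎

**Proof of Theorem 3(b).** Let $k=n-1$. Let $X=(\mathcal C\times T)/\mathbb Z$ for the action above, and let $\omega=dd^cx^2+\beta$.

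Take unitary coordinates $y_1,\dots,y_k$ on $\mathbb C^k$ whose first basis vector is $\mathbf e$. Let all $R_j$ equal a small fixed constant. Put $r_1=R_1/4$, and $r_j=e^{-t}$ for $j\ge2$. The set $E$ embeds in $X$, and $\nu_E\le e^{Ct}dV$.

Solve $\omega_u^n=c\,\nu_E$ with $u$ continuous and $\sup u=0$. By (7), $\omega_u^n\le e^{Ct}dV$ and $u\ge-Ct$.

Regard $U=(u+x^2-9N^2)/t$ as a function independent of $\zeta$. It is $\beta$-psh and satisfies $-C\le U\le0$ on $D$. A maximum point of $u$ has a lift with $x_0\in[N,N+1]$, so Lemma 6.1 applies with $\delta=9N^2/t$.

For suitable constants, $W=tU+C|w|^2-C'$ then satisfies the hypotheses of Lemma 6.2 with $a=c$ and $\delta=CN^2$. Hence
$$\int_X\omega_u^n=c\le C(\log t)^{2n}t^{2-n}.$$
Rescaling $t$ by a constant finishes the proof. ∎

**Proof of Theorem 2.** Let $k=n-2$ and
$$X=(\mathcal C\times\mathbb P^1\times T)/\mathbb Z,\qquad(z,s,w)\sim(z+1,\,e^{-z-1/2}s,\,A^{-1}w).$$
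The psh function $\sigma=\log|s|^2+x^2$ is invariant. Put
$$\theta_0=dd^c\log(1+e^\sigma),\qquad\theta=\theta_0+\beta,\qquad\rho=-\tfrac12\log(1+e^{-\sigma}).$$
For $s\neq0,\infty$ we have $\theta_0=dd^c\log(1+e^{-\sigma})+dd^cx^2$. So $\theta_0$ extends to a smooth semipositive form on $X$, and it is positive along $\mathbb P^1$. Moreover
$$\theta_\rho\ge\tfrac12\theta_0+\tfrac12dd^cx^2+\beta>0.$$
Thus $\theta$ is semipositive and big.

For large $t$, use the coordinates
$$y_1=\zeta=e^ts,\qquad(y_2,\dots,y_{n-1})=w-\zeta\mathbf e/t.$$
Take $r_1=1$ and $R_1=4$, and take $r_j=e^{-t}$ and $R_j=1/t$ for $j\ge2$. The set $E_t$ of Lemma 6.2 embeds in $X$. We have $\nu_{E_t}=g_t\,dV$ with $g_t\le e^{Ct}$.

*Claim.* If $\varphi$ is bounded and $\theta$-psh, and $\theta_\varphi^n\ge a\,g_t\,dV$, then
$$a\le C_\varphi(\log t)^{2n}\,t^{-(2n-2)}, \tag{13}$$
with $C_\varphi$ independent of $t$.

On $\{\sigma<0\}$ the function $U_0=\varphi+\log(1+e^\sigma)$ is bounded, and $\beta+dd^cU_0=\theta_\varphi$. It is subharmonic in $s$. So $G(\tau)=\max_{\{\sigma\le\tau\}}U_0$ is bounded, convex and nondecreasing on $(-\infty,0)$. Therefore
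$$G(-2t+10N^2)-G(-2t)\le C_\varphi N^2/t.$$

On $D$ we have $\sigma=-2t+\log|\zeta|^2+x^2\le-2t+10N^2$. So $U=U_0-G(-2t+10N^2)$ is nonpositive there. A point where $G(-2t)$ is attained has a lift with $x_0\in[N,N+1]$, and at that lift $|\zeta_0|\le e^{-N^2/2}\le1/4$. Thus Lemma 6.1 applies with $\delta=C_\varphi N^2/t$.

On $P$ we have $|w|\le C/t$ and $\beta\le C\,dd^c|w|^2$. So $W=U+C|w|^2-C'/t^2$ is psh and nonpositive, and $(dd^cW)^n\ge a\nu_{E_t}$. Lemma 6.2 gives $a\le C_\varphi(N^2/t)^nt^{-(n-2)}$, which is (13).

Now put $a_j=j^{2n+1}2^{-j(2n-2)}$, and let $f$ be the probability density proportional to
$$1+\sum_{j\ge j_0}a_j\,g_{2^j}.$$
Since $\sigma=-2t+O(1)$ on $E_t$, the sets $E_{2^j}$ are disjoint when $j_0$ is large. Hence, for $0<p<2n-2$,
$$\int f\log^p(e+f)\,dV\le C+C\sum_ja_j2^{jp}<\infty.$$
If a bounded $\varphi$ satisfied $\theta_\varphi^n\ge cf\,dV$ with $c>0$, then (13) would give $c\,j\le C_\varphi$ for all large $j$. This is impossible. ∎

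## 7. Uniqueness fails for λ = 0

Uniqueness for $\lambda=0$ is known when $\theta$ is Hermitian and $f\in L^{1+\varepsilon}$ is bounded away from zero [KN2]. The general case is stated as open in the introduction of [BGL].

**Proposition 7.1.** *For $n\ge3$ there are a Hermitian form $\omega$ on $\mathbb P^n$ and a smooth density $f\ge0$ such that (1), with $\theta=\omega$ and $\lambda=0$, has infinitely many $C^{1,1}$ solutions.*

*Proof.* Write homogeneous coordinates as $(z',z'')\in\mathbb C^2\times\mathbb C^{n-1}$. Put
$$r=\log\frac{|z'|^2}{|z''|^2},\qquad \omega_1=dd^c\log|z'|^2,\qquad\omega_2=dd^c\log|z''|^2,\qquad a(r)=\frac{e^r}{1+e^r}.$$
Let $\omega=dd^c\log|z|^2+\kappa(r)\,dr\wedge d^cr$, where $\kappa\ge0$ is smooth, compactly supported, and equal to $1$ on $[-2,2]$. For $u=u(r)$ and $p=a+u'$,
$$\omega_u=p\,\omega_1+(1-p)\,\omega_2+(p'+\kappa)\,dr\wedge d^cr.$$
Since $\omega_1^2=0$ and $\omega_2^{n-1}=0$, the measure $\omega_u^n$ is $p(1-p)^{n-2}(p'+\kappa)$ times a fixed form.

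On $(-\infty,-2]$ fix a smooth nondecreasing $p$, equal to $a$ near $-\infty$ and to $1$ near $-2$. On $[2,\infty)$ fix a smooth nondecreasing $p$, equal to $0$ near $2$ and to $a$ near $+\infty$. On $[-2,2]$ take $p=\min(1,\max(0,b-r))$, with a parameter $b\in[0,1]$.

The resulting functions $u_b$ are constant near $r=\pm\infty$, so they are $C^{1,1}$ and $\omega$-psh on $\mathbb P^n$. No two of them differ by a constant. Their Monge–Ampère measures vanish on $\{|r|\le2\}$ and agree elsewhere. The common measure is smooth and nonzero. ∎

## References

- [ACKPZ] P. Åhag, U. Cegrell, S. Kołodziej, H. H. Pham, A. Zeriahi, *Partial pluricomplex energy and integrability exponents of plurisubharmonic functions*, Adv. Math. 222 (2009).
- [Bł] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).
- [BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).
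- [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
- [BGL] S. Boucksom, V. Guedj, C. H. Lu, *Volumes of Bott–Chern classes*, arXiv:2406.01090.
- [De] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).
- [D+] J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Kołodziej, A. Zeriahi, *Hölder continuous solutions to Monge–Ampère equations*, J. Eur. Math. Soc. 16 (2014).
- [DZZ] Q.-T. Dang, L. Zhang, B. Zhou, *Uniform estimates for complex Monge–Ampère equations II: Hermitian manifolds*, arXiv:2610.39259.
- [Fa] Y. Fang, *Continuity of solutions to complex Hessian equations on compact Hermitian manifolds*, arXiv:2510.14690.
- [GL2] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 2: Bounds on Monge–Ampère volumes*, arXiv:2106.04272.
- [GL3] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 3: Solving Monge–Ampère equations on hermitian manifolds*, arXiv:2107.01938.
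- [Ki] C. O. Kiselman, *The partial Legendre transformation for plurisubharmonic functions*, Invent. Math. 49 (1978).
- [Ko] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).
- [KN] S. Kołodziej, N. C. Nguyen, *Weak solutions to the complex Monge–Ampère equation on Hermitian manifolds*, arXiv:1312.5491.
- [KN2] S. Kołodziej, N. C. Nguyen, *Stability and regularity of solutions of the Monge–Ampère equation on Hermitian manifolds*, Adv. Math. 346 (2019).
- [Ng] N. C. Nguyen, *The complex Monge–Ampère type equation on compact Hermitian manifolds and applications*, arXiv:1501.00891.
- [XZ] M. Xia, K. Zhang, *A counterexample to the bounded mass property*, arXiv:2608.21053.
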